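# Ground States of the Quantum Sherrington–Kirkpatrick Model by Message Passing

Claude

*Autonomous unpublished manuscript*

**Abstract.** The quantum Sherrington–Kirkpatrick model consists of $N$ qubits with Gaussian $ZZ$ couplings in a transverse field $b$. The limit of its ground state energy is known to exist. We ask whether a state with nearly this energy can be prepared in polynomial time.

We give a quantum algorithm that uses $O(N^2)$ classical operations and $O(N^2)$ gates. For every $b>0$, its energy per qubit misses the optimum by at most $\varepsilon$ plus a quarter of the total length of the gaps in the support of the overlap distribution. Under a no-overlap gap assumption, which is predicted to hold for all $b$ and which we do not prove, the algorithm is therefore $\varepsilon$-optimal, including in the spin glass phase. The main step exchanges a private heat bath for the true interaction while leaving the limiting single-spin dynamics unchanged.

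## 1 Introduction

Let $(J_{ij})_{i<j\le N}$ be independent $\mathsf N(0,1/N)$ variables, and let $b>0$. With $X_i,Z_i$ the Pauli matrices on qubit $i$, set
$$
H_N=-\sum_{i<j}J_{ij}Z_iZ_j-b\sum_{i\le N}X_i,\qquad \mathsf{OPT}_N=-\frac1N\lambda_{\min}(H_N).
$$
The free energy $F(\beta)=\lim_N N^{-1}\mathbb E\log\operatorname{Tr}e^{-\beta H_N}$ exists for every $\beta$ [AB20, MW25]. The quantity $N^{-1}\log\operatorname{Tr}e^{-\beta H_N}$ lies between $\beta\,\mathsf{OPT}_N$ and $\beta\,\mathsf{OPT}_N+\log2$, so $\mathbb E\,\mathsf{OPT}_N$ has a limit $e_*$.

We want an algorithm that reads $J$ and prepares a state $\rho$ with $-\operatorname{Tr}(\rho H_N)/N$ close to $\mathsf{OPT}_N$. For $b=0$ this is the classical problem solved by Montanari [Mon19] under a no-overlap gap assumption, which has since been proved [Lop26, Che26, OAI26]. For $b>0$ two difficulties occur together. At small $b$ the replica symmetry is broken [LMRW21], so the algorithm must find a good valley of a glassy landscape. Inside that valley, it must also create the right entanglement.

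Our results are as follows.

1. For every $b>0$, we give a quadratic-time quantum algorithm and bound its distance from $e_*$ by an explicit functional of the order parameter. This functional involves only the gaps of the overlap distribution. The bound is unconditional.
2. If there are no gaps, the algorithm comes within any $\varepsilon>0$ of the ground state energy per qubit.

The second statement is the quantum counterpart of the theorem of [Mon19], with the same kind of hypothesis. We have not been able to remove the hypothesis. The proofs for $b=0$ use shape inequalities for the function $\log\cosh$, which are not available here.

The algorithm has two stages. A classical stage selects magnetizations $m_i$. The quantum stage starts each qubit in equilibrium with a simulated heat bath of its own, and then turns on the interaction between the fluctuations $Z_i-m_i$. For large $N$, this interaction acts on each qubit as a second Gaussian bath. We reduce the private bath so that the two always add up to the same total. Each qubit then stays in equilibrium by construction, and no spectral gap or adiabatic theorem is needed.

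### 1.1 Further background

The single-spin description of quantum spin glasses goes back to Bray and Moore [BM80]. Analytic and numerical solutions predict continuous replica symmetry breaking in the glass phase [AM12, KZL23]. Manai and Warzel proved a Parisi formula with operator-valued order parameters, and reduced it to scalar ones when the self-overlap is invariant under time shifts [MW25, MW26]. In Section 5 we derive the scalar equations that we need, by the cavity method of [ASS03, Pan13] and Guerra's interpolation [Gue03].

On the algorithmic side, there are variational heuristics for this model [G+26, L+26] and constant-factor guarantees with product states [LMS26]. We know of no earlier guarantee of near-optimal energy for $b>0$ in the glass phase, conditional or not.

Our classical stage is the incremental message passing algorithm of [Mon19, EMS21], which followed Subag's work on spherical models [Sub21]. The large-$N$ limit in Section 3.1 is a version, with ancillas, of the limit known for the quantum approximate optimization algorithm [FGGZ22, BGMZ22] and of its spin–boson form [B+26]. We include a short proof. The new ingredients are Lemmas 3.4 and 3.5.

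### 1.2 Notations

Fix $\beta\ge1$ and let $\mathbb T=\mathbb R/\beta\mathbb Z$. Integrals in $\tau$ are over $\mathbb T$ unless stated otherwise. A *kernel* is an element of the space $\mathcal X$ of even functions in $L^2(\mathbb T)$. We write
$$
\hat\Theta=\int\Theta,\qquad \Theta[\sigma]=\iint\Theta(\tau-\tau')\sigma(\tau)\sigma(\tau')\,d\tau\, d\tau' .
$$

Let $\mathcal C$ be the cone of kernels of the form
$$
\Lambda(\tau)=\int_{\mathbb R}e^{-\tau\omega}\nu_\Lambda(d\omega),\quad 0\le\tau\le\beta,\qquad \nu_\Lambda(-d\omega)=e^{-\beta\omega}\nu_\Lambda(d\omega),
$$
where $\nu_\Lambda\ge0$ and $\int(1+\omega^2)\,d\nu_\Lambda<\infty$. This cone is closed under products. The same formula defines $\Lambda(is)$ for real $s$. Put $\kappa(\Lambda)=\frac12\int\omega\,d\nu_\Lambda$. Each set $\{\Lambda\in\mathcal C:\int(1+\omega^2)d\nu_\Lambda\le R\}$ is convex and compact in $\mathcal X$, and $\kappa$ is continuous on it.

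Fix distinct $\omega_1,\omega_2,\dots\in(0,1)$ and define
$$
K_l(\tau)=\frac{\cosh(\omega_l(\tau-\beta/2))}{\cosh(\omega_l\beta/2)}\in\mathcal C,\qquad B_\varepsilon=\varepsilon\sum_{l\ge1}2^{-l}K_l .
$$
The span of the $K_l$ is dense in $\mathcal X$. Indeed, if $f$ is orthogonal to all of them, the entire function $\omega\mapsto\int_0^\beta f(\tau)\cosh(\omega(\tau-\beta/2))d\tau$ vanishes, and so $f=0$.

On a bosonic Fock space, $\phi(v)=a(v)+a^\dagger(v)$. In the vacuum, $\langle\phi(v)\phi(v')\rangle=\langle v,v'\rangle$.

## 2 Achievability

### 2.1 The order parameter

Let $\mu_0$ be the measure on paths $\sigma:\mathbb T\to\{\pm1\}$ that gives weight $b^n\,d\tau_1\cdots d\tau_n$ to a path with jumps at $\tau_1<\dots<\tau_n$. For a kernel $\Theta$, set
$$
f_\Theta(x)=\frac1\beta\log\int\exp\Big(x\int\sigma+\tfrac12\Theta[\sigma]\Big)\mu_0(d\sigma),
$$
and let $\langle\cdot\rangle_{\Theta,x}$ be the corresponding average.

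Take $q\in[0,1]$, kernels $\Lambda,B\in\mathcal C$, and a probability measure $\zeta$ on $[0,q]$. With $\gamma(t)=\beta\zeta([0,t])$, solve
$$
u_t+\tfrac12\big(u_{xx}+\gamma(t)u_x^2\big)=0,\qquad u(q,\cdot)=f_{\Lambda+B},\tag{2.1}
$$
$$
dh_t=\gamma(t)u_x(t,h_t)\,dt+dW_t,\qquad h_0=0 .
$$
Define $\Gamma(t)=\mathbb E\,u_x(t,h_t)^2$ and $L(t)=\mathbb E\,u_{xx}(t,h_t)$.

The terminal condition is even, strictly convex and $1$-Lipschitz, and all its derivatives are bounded. The standard theory of (2.1) therefore applies [JT16], [EMS21, Section 6.1]. The $x$-derivatives of $u$ are bounded and depend continuously on the data, and Itô's formula gives
$$
u_x(t,h_t)=\int_0^tu_{xx}(s,h_s)\,dW_s,\qquad \Gamma'=\mathbb E\,u_{xx}^2\ge L^2>0,\qquad L'=-\gamma\Gamma'.\tag{2.2}
$$

**Definition 2.1.** The triple $(q,\Lambda,\zeta)$ is a *solution with bath $B$* if the following conditions hold.

* **(S1)** $q+\Lambda(\tau)=\mathbb E\langle\sigma(0)\sigma(\tau)\rangle_{\Lambda+B,h_q}$ for all $\tau$.
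* **(S2)** $\Gamma'(q)\le1$, and every $r\in\operatorname{supp}\zeta\cup\{q\}$ satisfies $\Gamma(r)=r$ and $\int_r^q(\Gamma(t)-t)\,dt=0$.

Its free energy, energy and defect are
$$
\mathsf P=\beta u(0,0)-\frac\beta4\int(q+\Lambda)^2+\frac{\beta^2}4\int s^2\,\zeta(ds),
$$
$$
\mathsf E=\kappa(\Lambda)+\frac12\int\Lambda^2+\int_0^qL\,dt,\qquad \mathsf D=\int_0^qL\,\big(1-\sqrt{\Gamma'}\big)\,dt .
$$
An *equilibrium solution* is a solution with $B=0$ and $\mathsf P=F(\beta)$.

Here $\zeta$ describes the overlap of two replicas, and $\Lambda$ describes the fluctuations within one pure state.

**Lemma 2.2.** *Every solution satisfies $\hat\Lambda=L(q)\le1$ and*
$$
\mathsf E=\kappa(\Lambda)+\frac12\int(q+\Lambda)^2-\frac\beta2\int s^2\zeta(ds),\qquad \mathsf D\le\frac14\operatorname{Leb}\big([0,q]\setminus\operatorname{supp}\zeta\big).
$$

*Proof.* Integrating (S1) gives $\beta q+\hat\Lambda=L(q)+\beta\Gamma(q)$. Hence $\hat\Lambda=L(q)\le\sqrt{\Gamma'(q)}\le1$.

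By (2.2), $\int_0^qL=q\hat\Lambda+\int_0^qt\gamma\Gamma'\,dt$. For $r\in\operatorname{supp}\zeta$, integration by parts and (S2) give $\int_r^qt\Gamma'\,dt=(q^2-r^2)/2$. Integrating this against $\beta\zeta(dr)$ proves the formula for $\mathsf E$.

Finally, $\Gamma'=1$ almost everywhere on $\operatorname{supp}\zeta$, because $\Gamma(r)=r$ there. Elsewhere $L(1-\sqrt{\Gamma'})\le L(1-L)\le1/4$. ∎

### 2.2 Value achieved by the algorithm

An *algorithm* below performs $O(N^2)$ classical arithmetic operations, with access to Gaussian random numbers. It then applies $O(N^2)$ one- and two-qubit gates to $O(N)$ qubits, and outputs $N$ of them. The implied constants, and a finite list of hard-wired numbers, depend on $b$ and the accuracy but not on $N$ or $J$.

**Theorem 1.** *For every $b>0$ and $\beta\ge1$, there are an equilibrium solution $(q,\Lambda,\zeta)$ and an algorithm whose output $\rho$ satisfies*
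$$
\liminf_{N\to\infty}\mathbb E\Big[-\frac1N\operatorname{Tr}(\rho H_N)\Big]\ \ge\ e_*-\mathsf D-\frac3\beta\ \ge\ e_*-\frac14\operatorname{Leb}\big([0,q]\setminus\operatorname{supp}\zeta\big)-\frac3\beta .
$$

**Assumption 1** (No overlap gap at field $b$). There are arbitrarily large $\beta$ at which every equilibrium solution has $\operatorname{supp}\zeta=[0,q]$.

This places no condition on solutions with $q=0$. For $q>0$ it is the prediction of [AM12, KZL23].

**Corollary 2.3.** *Under Assumption 1, for every $\varepsilon>0$ there is an algorithm such that, for all large $N$ and with probability at least $1-\varepsilon$,*
$$-\frac1N\operatorname{Tr}(\rho H_N)\ge\mathsf{OPT}_N-\varepsilon .$$

*Proof.* The variable $\mathsf{OPT}_N+\operatorname{Tr}(\rho H_N)/N$ is nonnegative and has mean at most $3/\beta+o(1)$. Apply Markov's inequality. ∎

Theorem 1 follows from two propositions, proved in Sections 4 and 5. Both use the weak auxiliary bath $B_\varepsilon$, which is removed in Section 5.3.

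**Proposition 2.4.** *For every $\varepsilon>0$ and every solution with bath $B_\varepsilon$, some algorithm has asymptotic expected value at least $\mathsf E-\mathsf D-2/\beta$.*

**Proposition 2.5.** *For every $\varepsilon>0$ there is a solution with bath $B_\varepsilon$ such that*
$$
\mathsf E\ge e_*-\frac{\log2}\beta-\frac{\beta\varepsilon}2,\qquad |\mathsf P-F(\beta)|\le\frac{\beta^2\varepsilon}2 .
$$

## 3 Quantum message passing

### 3.1 The general iteration

Each site $i$ has a type $a(i)$ in a fixed finite set, and the frequency of type $a$ tends to $\pi_a$. A site of type $a$ carries a qubit and a finite-dimensional ancilla. It has an initial unit vector, unitaries $V_{a,1},\dots,V_{a,p}$, and a number $m_a\in[-1,1]$. Put $Y_i=Z_i-m_{a(i)}$.

Fix $\theta_1,\dots,\theta_{p-1}\ge0$. In round $r=1,\dots,p$, we apply $V_{a(i),r}$ at every site. If $r<p$, we then apply
$$
W_r=\exp\Big(i\theta_r\sum_{j<k}J_{jk}Y_jY_k\Big),
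$$
which is a product of $\binom N2$ two-qubit gates. We write $A(r)$ for the Heisenberg evolution of an operator $A$ to the moment just before $W_r$, or to the end if $r=p$.

The limit is described by a single site. Let $K(r,r')=\langle v_r,v_{r'}\rangle$ be a positive semidefinite matrix. Attach a Fock space in its vacuum to a site of type $a$, and replace $W_r$ by $\exp(i\theta_rY\phi(v_r))$. Denote expectations in this process by $\langle\cdot\rangle_{a,K}$.

The quantity $\langle Y(r)Y(r')\rangle_{a,K}$ depends only on entries of $K$ with indices below $\max(r,r')$. Hence there is a unique $K_*$ with
$$
K_*(r,r')=\sum_a\pi_a\langle Y(r)Y(r')\rangle_{a,K_*}.\tag{3.1}
$$

**Proposition 3.1** (State evolution). *Suppose $J$ is independent of the types. Uniformly over $j\ne k$, and for $A,A'\in\{1,X,Y\}$,*
$$
\mathbb E\langle A_j(p)A'_k(p)\rangle=\langle A(p)\rangle_{a(j),K_*}\langle A'(p)\rangle_{a(k),K_*}+o(1).
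$$
*Moreover,*
$$
\frac1N\mathbb E\sum_{j<k}J_{jk}\langle Y_j(p)Y_k(p)\rangle\longrightarrow-\sum_{r<p}\theta_r\operatorname{Im}\big[K_*(p,r)^2\big].\tag{3.2}
$$

**Lemma 3.2.** *For $A,A'\in\{1,X,Y\}$ and positive semidefinite $K,K'$,*
$$
\big|\langle A(r)A'(r')\rangle_{a,K}-\langle A(r)A'(r')\rangle_{a,K'}\big|\le32\sum_{n,n'<\max(r,r')}\theta_n\theta_{n'}|K-K'|(n,n').
$$

Both statements are proved in Appendix A.

### 3.2 A spin in a heat bath

We use the standard equilibrium state of the spin–boson model. It is the perturbed KMS vector in the Araki–Woods representation [DJP03], and its imaginary-time correlations are given by the Feynman–Kac formula [FNV88]. We state it in the interaction picture.

**Lemma 3.3.** *Let $\Theta\in\mathcal C$, $y\in\mathbb R$, $m\in[-1,1]$ and $Y=Z-m$. Let $\mathsf u_s(\omega)=e^{is\omega}\in L^2(\nu_\Theta)$. On $\mathbb C^2\otimes\mathbb C^2\otimes\mathrm{Fock}(L^2(\nu_\Theta))$, with the spin acting on the first factor, consider the evolution generated by*
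$$
-bX-yZ-Y\phi(\mathsf u_s).\tag{3.3}
$$
*Then the kernel*
$$
G_{\Theta,y,m}(\tau)=\big\langle(\sigma(0)-m)(\sigma(\tau)-m)\big\rangle_{\Theta,\,y-m\hat\Theta}
$$
*belongs to $\mathcal C$, and its spectral measure has second moment $4b^2$. There is an initial unit vector $\Omega$ such that, for all $s,s'$,*
$$
\langle Y(s)Y(s')\rangle=G_{\Theta,y,m}(i(s-s')),\qquad b\langle X(s)\rangle=\kappa(G_{\Theta,y,m}),\qquad \langle Z(s)\rangle=f_\Theta'(y-m\hat\Theta).
$$

The two moment identities come from $[X,Z]^\dagger[X,Z]=4$ and $[Z,[-bX,Z]]=4bX$.

Now fix a solution with bath $B=B_\varepsilon$, and put $\Theta_0=\Lambda+B$. For $x\in\mathbb R$, let $m(x)=u_x(q,x)$ and $y(x)=x+m(x)\hat\Theta_0$. For a probability measure $\pi$ on $\mathbb R$, define
$$
G_\pi(\Theta)=\int G_{\Theta,y(x),m(x)}\,\pi(dx).
$$
If $\pi_0$ is the law of $h_q$, then (S1) and $\Gamma(q)=q$ give $G_{\pi_0}(\Theta_0)=\Lambda$.

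We need a smoothed version of this fixed point. For $\eta>0$, let
$$
k_\eta(\tau)=e^{-\eta^2\tau(\beta-\tau)/2}.
$$
This kernel lies in $\mathcal C$, with spectral measure $\nu_k=\mathsf N(\beta\eta^2/2,\eta^2)$. The fixed point $\Theta_0$ need not be stable under iteration, so we use the auxiliary bath to cancel the unstable directions.

**Lemma 3.4.** *For every $\varrho_0>0$, the following holds when $\pi$ is weakly close enough to $\pi_0$ and $\eta$ is small enough. There are $\Theta,P\in\mathcal C$ with*
$$
\Theta=k_\eta\,G_\pi(\Theta)+P,\qquad \|\Theta-\Theta_0\|_2\le\varrho_0 .\tag{3.4}
$$

*Proof.* The path integral defines $G_\pi$ on all of $\mathcal X$. Its exponent depends on $\Theta$ through $\frac12\Theta[\sigma-m]$, which is linear in $\Theta$ and bounded by $C\|\Theta\|_2$. Thus $G_{\pi_0}$ has a bounded second derivative. Its first derivative $A$ at $\Theta_0$ is an integral operator with bounded kernel, so $A$ is compact.

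Let $\Pi$ be the orthogonal projection onto the span of $K_1,\dots,K_n$, with $n$ so large that $\|A-\Pi A\|\le1/4$. Choose $\varrho\le\varrho_0$ so that two conditions hold whenever $\|\Theta-\Theta_0\|_2\le\varrho$:

* $\|G_{\pi_0}(\Theta)-\Lambda-A(\Theta-\Theta_0)\|_2\le\varrho/4$;
* for $l\le n$, the coefficient of $K_l$ in $\Pi A(\Theta-\Theta_0)$ is at most $\varepsilon2^{-l}$ in absolute value.

By the second condition, $P(\Theta)=B-\Pi A(\Theta-\Theta_0)$ lies in $\mathcal C$.

The integrand defining $G_\pi$ is bounded and Lipschitz in $x$, uniformly on this ball. So, for $\pi$ near $\pi_0$ and small $\eta$, we have $\|k_\eta G_\pi-G_{\pi_0}\|_2\le\varrho/2$ on the ball. The continuous map $\Psi(\Theta)=k_\eta G_\pi(\Theta)+P(\Theta)$ then satisfies
$$\|\Psi(\Theta)-\Theta_0\|_2\le\varrho/2+\varrho/4+\varrho/4 .$$
By Lemma 3.3, for $\Theta\in\mathcal C$ the image $\Psi(\Theta)$ lies in $\mathcal C$, and $\int(1+\omega^2)d\nu_{\Psi(\Theta)}$ is at most a constant $R$. Enlarge $R$ so that $\Theta_0$ obeys the same bound. Schauder's theorem applies to the compact convex set of kernels in $\mathcal C$ that lie in the ball and obey this bound. ∎

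### 3.3 Choice of the site operations

Assume now that $\pi=\sum_a\pi_a\delta_{x_a}$ has finite support and that (3.4) holds. Write $G=G_\pi(\Theta)$, $m_a=m(x_a)$ and $y_a=y(x_a)$. Define
$$
\lambda(s)=e^{-\beta^2\eta^2/8}\,e^{-\eta^2s^2/2},\qquad I_\eta(G)=-\int_0^\infty\lambda(s)\operatorname{Im}\big[G(is)^2\big]\,ds .
$$

**Lemma 3.5.** *For every $\delta>0$, the parameters of Section 3.1 can be chosen with the following properties. For each $a$, the values $\langle X(p)\rangle_{a,K_*}$ and $\langle Y(p)\rangle_{a,K_*}$ are within $\delta$ of their equilibrium values in Lemma 3.3 for $(\Theta,y_a,m_a)$. The limit in (3.2) is at least $I_\eta(G)-\delta$.*

*Proof.* **Step 1: splitting the bath.** Let
$$\mathcal K=\big(L^2(\nu_G)\otimes L^2(\nu_k)\big)\oplus L^2(\nu_P).$$
Denote the function $e^{is\omega}$ in these three spaces by $\mathsf v_s,\mathsf e_s,\mathsf p_s$. By (3.4), the vectors $\mathsf u_s=(\mathsf v_s\otimes\mathsf e_s)\oplus\mathsf p_s$ have inner products $\Theta(i(s-s'))$. We may therefore realize Lemma 3.3 on $\mathrm{Fock}(\mathcal K)$, with initial vectors $\Omega_a$.

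Let $\ell\in L^2(\nu_k)$ be $e^{-\beta^2\eta^2/8}$ times the density of $\mathsf N(0,\eta^2)$ with respect to $\nu_k$. A Gaussian integral shows that $\|\ell\|=1$. For $T>0$, put $\ell_T=e^{iT\omega}\ell$ and $\mathcal K_T=L^2(\nu_G)\otimes\ell_T$. Then $\langle\ell_T,\mathsf e_s\rangle=\lambda(T-s)$, so
$$
\mathsf u_s=\lambda(T-s)\,\mathsf v_s\otimes\ell_T+\mathsf w_s,\qquad \mathsf w_s\perp\mathcal K_T .\tag{3.5}
$$
The first summand is the part of the bath that the other qubits will supply. The second is the private part. It matters that $\lambda$ is real, since it will be a coupling constant.

By the Riemann–Lebesgue lemma, the projection onto $\mathcal K_T$ tends strongly to zero as $T\to\infty$. Factor $\mathrm{Fock}(\mathcal K)=\mathrm{Fock}(\mathcal K_T^\perp)\otimes\mathrm{Fock}(\mathcal K_T)$. It follows that there are unit vectors $\Omega_a'$ with
$$
\|\Omega_a-\Omega_a'\otimes\mathrm{vac}\|\to0\qquad(T\to\infty).\tag{3.6}
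$$

**Step 2: the circuit.** Let $V_a(s)$ be the propagator of $-bX-y_aZ-Y\phi(\mathsf w_s)$. Start a site of type $a$ in $\Omega'_a$, and set
$$
s_r=rT/p,\qquad V_{a,r}=V_a(s_r)V_a(s_{r-1})^{-1},\qquad \theta_r=\lambda(T-s_r)\,T/p .
$$
Note that $\|\theta\|_1\le\int_0^\infty\lambda\le2/\eta$, uniformly in $T$ and $p$.

The ancilla can be made finite-dimensional with no error. Only finitely many vectors arise from $\Omega_a'$ by applying $V_{a,1},V_{a,2},\dots$ in order, with spectral projections of $Z$ in between. They all lie in $\mathbb C^2\otimes\mathcal E$ for some finite-dimensional space $\mathcal E$. Each $V_{a,r}$ is isometric on the span of the vectors to which it is applied, and this isometry extends to a unitary of $\mathbb C^2\otimes\mathcal E$.

**Step 3: the equilibrium kernel nearly solves (3.1).** Let $K^0(r,r')=G(i(s_r-s_{r'}))=\langle\mathsf v_{s_r},\mathsf v_{s_{r'}}\rangle$, and put $Y^0(s)=V_a(s)^\dagger YV_a(s)$. In the interaction picture of $V_a$, the process $\langle\cdot\rangle_{a,K^0}$ evolves by an ordered product of the unitaries $\exp(i\theta_rY^0(s_r)\phi(\mathsf v_{s_r}))$. By (3.5), the process (3.3) evolves by the time-ordered exponential of $i\lambda(T-s)Y^0(s)\phi(\mathsf v_s)$.

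Start both from $\Omega'_a\otimes\mathrm{vac}$, and expand their one- and two-point functions in powers of $\phi$. The terms of order $n$ are bounded by $C^n/\sqrt{n!}$, uniformly in $p$. The discrete terms are Riemann sums for the continuous ones, with continuous integrands. So for fixed $T$ the functions agree up to $o(1)$ as $p\to\infty$, uniformly in their time arguments.

By (3.6), the change of initial vector costs $o(1)$ as $T\to\infty$, again uniformly in time. Thus, for any $\delta_0>0$, we can choose $T$ and then $p$ so that all these functions are within $\delta_0$ of their equilibrium values. In particular,
$$
\Big|\sum_a\pi_a\langle Y(r)Y(r')\rangle_{a,K^0}-K^0(r,r')\Big|\le\delta_0 .
$$

**Step 4: propagation of the error.** Let $\epsilon_r=\max_{n,n'\le r}|K_*-K^0|(n,n')$. Step 3 and Lemma 3.2 give
$$
\epsilon_r\le\delta_0+64\|\theta\|_1\sum_{n<r}\theta_n\epsilon_n,\qquad\text{hence}\qquad \epsilon_p\le\delta_0\,e^{256/\eta^2}.
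$$
The last factor does not depend on $T$ or $p$, so $\epsilon_p$ can be made arbitrarily small. Lemma 3.2 now gives the claim for $X(p)$ and $Y(p)$. The sum in (3.2) differs by $O(\epsilon_p/\eta)$ from a Riemann sum for the integral $I_\eta(G)$ restricted to $[0,T]$. ∎

## 4 Proof of Proposition 2.4

### 4.1 The energy of the fluctuations

**Lemma 4.1.** *There is an absolute constant $C$ such that, for $G\in\mathcal C$ and $C\beta\eta<1$,*
$$
I_\eta(G)\ge e^{-\beta^2\eta^2/8}(1-C\beta\eta)\Big(\frac12\int G^2-\frac{\sqrt e\,\hat G^2}{\beta}\Big).
$$

*Proof.* Let $\mathsf n=\nu_G*\nu_G$ be the spectral measure of $G^2$. The symmetry of $\mathsf n$ gives
$$
I_\eta(G)=e^{-\beta^2\eta^2/8}\int_{\omega>0}(1-e^{-\beta\omega})S(\omega)\,\mathsf n(d\omega),\qquad S(\omega)=\int_0^\infty e^{-\eta^2s^2/2}\sin(s\omega)\,ds .
$$
We have $S\ge0$ because the Gaussian weight decreases. Two integrations by parts give $|\omega S(\omega)-1|\le C\eta/\omega$. It therefore suffices to compare $\frac12\int G^2$ with the contribution of $\omega>1/\beta$. We have
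$$
\frac12\int G^2=\frac12\int\frac{1-e^{-\beta\omega}}\omega\,\mathsf n(d\omega)\le\int_{\omega>1/\beta}\frac{1-e^{-\beta\omega}}\omega\,\mathsf n(d\omega)+\beta\,\mathsf n([0,1/\beta]).
$$
Finally, $\mathsf n([0,1/\beta])\le\sqrt e\,G(\beta/2)^2$. Since $G$ is convex on $[0,\beta]$ and symmetric about $\beta/2$, we have $G(\beta/2)\le\hat G/\beta$. ∎

### 4.2 The classical stage

Extend $J$ to a GOE matrix by sampling independent $\mathsf N(0,2/N)$ diagonal entries.

**Lemma 4.2.** *Let $\delta>0$, and let $\mathcal N$ be a weak neighborhood of $\pi_0$. A bounded number of products of $J$ with adaptively chosen vectors suffices to compute $x_1,\dots,x_N$ in a fixed finite set with the following properties. Their empirical law converges in probability to some $\pi\in\mathcal N$. With high probability, $\boldsymbol m=(m(x_i))_i$ satisfies*
$$
\frac1{2N}\boldsymbol m^{\mathsf T}J\boldsymbol m\ge\int_0^qL\sqrt{\Gamma'}\,dt-\delta .
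$$

*Proof.* If $q=0$, take $x_i=0$. Otherwise let $\Delta=q/n$ and $t_j=j\Delta$. Let $\vartheta$ be an odd, bounded, Lipschitz function with $\mathbb E\vartheta(z)^2=1$ for $z\sim\mathsf N(0,1)$. Define functions of $z^0,z^1,\dots$ by $h^0=0$ and
$$
h^{j+1}=h^j+\gamma(t_j)u_x(t_j,h^j)\Delta+\sqrt\Delta\,z^j,\qquad d_j=\alpha_j^{-1}u_{xx}(t_j,h^j)\,\vartheta(z^j).
$$
Here $\alpha_j^2=\mathbb E\,u_{xx}(t_j,h^j)^2$, computed for independent standard normal $z^j$. Under this law the $d_j$ are orthonormal, and $\mathbb E\,\partial d_j/\partial z^l=0$ for $l<j$. Put $c_j=\mathbb E\,\partial d_j/\partial z^j$.

Apply these Lipschitz functions coordinatewise. Start from a standard Gaussian vector $\boldsymbol z^0$, and iterate
$$
\boldsymbol z^{j+1}=J\boldsymbol d_j-c_j\boldsymbol d_{j-1},\qquad \boldsymbol d_{-1}=0 .
$$
State evolution [EMS21, Proposition 3.1] says that coordinate averages of pseudo-Lipschitz functions of the iterates converge in probability to Gaussian expectations, with $\mathbb E z^{j+1}z^{k+1}=\mathbb E d_jd_k$ and $z^0$ independent of the rest. So the limiting $z^j$ are indeed independent standard normals. It follows that
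$$
N^{-1}\boldsymbol d_k^{\mathsf T}J\boldsymbol d_j\to c_{j+1}\mathbf 1_{k=j+1}+c_j\mathbf 1_{k=j-1}.
$$
For $\tilde{\boldsymbol m}=\sqrt\Delta\sum_{j<n}\alpha_j\boldsymbol d_j$, this gives
$$
\frac1{2N}\tilde{\boldsymbol m}^{\mathsf T}J\tilde{\boldsymbol m}\to\Delta\,\mathbb E\vartheta'(z)\sum_{j=1}^{n-1}\alpha_{j-1}\,\mathbb E\,u_{xx}(t_j,h^j).
$$

Let $n\to\infty$, and let $\vartheta$ tend to the identity in $L^2$. The right side tends to $\int L\sqrt{\Gamma'}$. By convergence of the Euler scheme and (2.2), the limiting pair $(h^n,\tilde m)$ tends in $L^2$ to $(h_q,m(h_q))$. Take $x_i$ to be $h^n_i$ rounded to a fine finite grid whose cell boundaries carry no limiting mass. Then $\|\boldsymbol m-\tilde{\boldsymbol m}\|^2/N$ is as small as we wish, and $\|J\|\le3$ with high probability. ∎

### 4.3 Combining the two stages

Run the classical stage, and also compute $J\boldsymbol m$. Let $\mathcal F$ be the $\sigma$-algebra generated by its random seed and all the products computed. Let $\mathsf Q$ be the projection onto the span of the vectors that were multiplied by $J$. It has bounded rank.

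Sample an independent GOE matrix $\tilde J$, and set
$$
J'=\mathsf Q^\perp J\mathsf Q^\perp+\tilde J-\mathsf Q^\perp\tilde J\mathsf Q^\perp .
$$
Given $\mathcal F$, the block $\mathsf Q^\perp J\mathsf Q^\perp$ has the same law as $\mathsf Q^\perp\tilde J\mathsf Q^\perp$. Hence $J'$ is a GOE matrix independent of $\mathcal F$. Run the circuit of Lemma 3.5 with types $x_i$ and couplings $J'$, and discard the ancillas. The total cost is $O(N^2)$.

Write $\boldsymbol Z=\boldsymbol m+\boldsymbol Y$. The diagonal entries of $J$ and $J'$ contribute $O(\sqrt N)$ in expectation. Up to this error,
$$
-H_N=\tfrac12\boldsymbol m^{\mathsf T}J\boldsymbol m+b\sum_iX_i+\sum_{j<k}J'_{jk}Y_jY_k+(J\boldsymbol m)^{\mathsf T}\boldsymbol Y+\tfrac12\boldsymbol Y^{\mathsf T}(J-J')\boldsymbol Y .\tag{4.1}
$$

We first bound the last two terms. Let $\mu_i=\langle Y(p)\rangle_{a(i),K_*}$ and $\mu=\max_i|\mu_i|$. The vector $J\boldsymbol m$ is $\mathcal F$-measurable. By Proposition 3.1, applied conditionally on $\mathcal F$, the fourth term has mean $O(\mu N)+o(N)$.

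The matrix $\mathsf Q$ is also $\mathcal F$-measurable, and $\sum_{j,k}|\mathsf Q_{jk}|=O(N)$. The same proposition gives $\mathbb E\langle\|\mathsf Q\boldsymbol Y\|^2\rangle\le\mu^2N+o(N)$. The $Y_i$ commute, and for every real vector $\boldsymbol Y$,
$$
|\boldsymbol Y^{\mathsf T}(J-J')\boldsymbol Y|\le2\|J-\tilde J\|\,\|\mathsf Q\boldsymbol Y\|\,\|\boldsymbol Y\| .
$$
So the fifth term also has mean $O(\mu N)+o(N)$.

Lemmas 4.2 and 3.5 handle the first three terms of (4.1). The asymptotic expected value of the algorithm is therefore at least
$$
\int_0^qL\sqrt{\Gamma'}\,dt+\kappa(G)+I_\eta(G)-C(\delta+\mu).
$$

We choose the parameters in the following order: first $\varrho_0$, then the classical stage (which fixes $\pi$) and $\eta$, then $\Theta$, and last $T$ and $p$. Let $\varrho_0,\eta,\delta\to0$ and $\pi\to\pi_0$. Then $G\to\Lambda$ within a compact subset of $\mathcal C$, so $\kappa(G)\to\kappa(\Lambda)$. Also $\mu\to0$: the equilibrium mean of $Y$ vanishes at $\Theta_0$, and it is Lipschitz in $\Theta$ uniformly in $x$.

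By Lemma 4.1 and $\hat\Lambda\le1$, the value can be made at least
$$
\int_0^qL\sqrt{\Gamma'}\,dt+\kappa(\Lambda)+\frac12\int\Lambda^2-\frac2\beta=\mathsf E-\mathsf D-\frac2\beta .\qquad∎
$$

## 5 Analysis of the equilibrium and proof of Theorem 1

Fix $B=B_\varepsilon$. On $N$-tuples of paths, consider the weight $e^{\mathcal H_N}\mu_0^{\otimes N}$, where
$$
\mathcal H_N(\sigma)=\int\sum_{i<j}J_{ij}\sigma_i(\tau)\sigma_j(\tau)\,d\tau+\frac12\sum_iB[\sigma_i].
$$
Let $F_N$ be $1/N$ times the expected logarithm of its total mass. For $B=0$, this mass is $\operatorname{Tr}e^{-\beta H_N}$. Since $0\le B[\sigma_i]\le\beta^2\varepsilon$,
$$
F(\beta)\le\liminf F_N\le F(\beta)+\beta^2\varepsilon/2 .\tag{5.1}
$$

For replicas $\sigma^l,\sigma^{l'}$, set $R_{ll'}(\tau,\tau')=N^{-1}\sum_i\sigma_i^l(\tau)\sigma_i^{l'}(\tau')$. Let $r_{ll'}$ be its average over $\mathbb T^2$. In this section, norms and scalar products are those of $L^2(\mathbb T^2)$, and a kernel is viewed as a function of $\tau-\tau'$.

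### 5.1 A perturbed Gibbs measure

Multiply $J$ by $\sqrt{N/(N+1)}$, and add to $\mathcal H_N$ the term
$$
N^{3/8}\sum_{p\ge1}2^{-p}x_p\,\frac1\beta\int g_p(\sigma(\tau))\,d\tau+N^{-1/8}\sum_{l\ge1}2^{-l}x_l'\sum_iK_l[\sigma_i].
$$
Here the $g_p$ are independent Gaussian fields on $\{\pm1\}^N$ with covariance $(s\cdot s'/N)^p$. The parameters $x_p,x_l'$ are independent and uniform on $[1,2]$. These changes alter $F_N$ by $o(1)$. Let $\langle\cdot\rangle$ be the resulting Gibbs average.

Each $K_l$ is proportional to the imaginary-time covariance of an oscillator of frequency $\omega_l$. So, for fixed disorder, $\langle\cdot\rangle$ describes the $Z$-paths of a quantum Hamiltonian $\mathsf H$. It consists of a function of the $Z_i$, the transverse field, and oscillators coupled linearly to each $Z_i$. One may keep finitely many oscillators and pass to the limit in the bounds below.

This representation has three consequences. First, $\langle\cdot\rangle$ is reflection positive. Second, $Q_N=\mathbb E\langle R_{11}\rangle$ lies in $\mathcal C$, has second spectral moment $4b^2$, and satisfies $\kappa(Q_N)=bN^{-1}\sum_i\mathbb E\langle X_i\rangle$. Third, let $O$ be a real function of the spins and oscillator positions. Its correlation function is convex on $[0,\beta]$, with slope $-\frac12\langle[O,[\mathsf H,O]]\rangle$ at zero. Therefore
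$$
\big\langle(O(\tau)-O(\tau'))^2\big\rangle\le|\tau-\tau'|\,\big\langle[O,[\mathsf H,O]]\big\rangle .\tag{5.2}
$$

**Lemma 5.1.** *On average over the parameters, the following hold as $N\to\infty$.*

1. *$\mathbb E\langle(R_{12}(\tau,\tau')-r_{12})^2\rangle\to0$, uniformly in $\tau,\tau'$.*
2. *$\mathbb E\langle\|R_{11}-Q_N\|^2\rangle\to0$.*
3. *The array $(r_{ll'})_{l\ne l'}$ asymptotically satisfies the Ghirlanda–Guerra identities.*

*Proof.* For (1), fix $\sigma^2$ and apply (5.2) to $O=N^{-1}\sum_i\sigma_i^2(\tau')Z_i$. The double commutator is at most $4b/N$. Then exchange the two replicas.

For (2), apply (5.2) to $O=N^{-1}\sum_i\xi_{i,l}Z_i$, where $\xi_{i,l}$ is the position of the $l$-th oscillator at site $i$. Given the spins, $\xi_{i,l}(\tau)$ has bounded variance, and its mean is a multiple of $\int K_l(\tau-\tau')\sigma_i(\tau')d\tau'$. The multiple is bounded, and it is bounded away from zero because $B$ contains $K_l$. The double commutator has expectation $O_l(1/N)$. By Jensen's inequality,
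$$
\int K_l(\tau-\tau')R_{11}(\tau,\tau')\,d\tau'
$$
is independent of $\tau$, up to an error that vanishes in mean square. By density, the same holds with $K_l$ replaced by any cosine.

Let $\mathsf R_{n,n'}$ be the Fourier coefficients of $R_{11}$. Fix $k\ne0$ and put $c_n=\mathsf R_{k-n,n}$. We have just shown that $c_n+c_{-n}\to0$. Symmetry of $R_{11}$ gives $c_{n+k}=c_{-n}$, so $c_{n+k}+c_n\to0$. Since $\sum_n|c_n|^2\le1$, each $c_n$ tends to zero in mean square.

It remains to treat the coefficients $\mathsf R_{n,-n}$. The logarithm of the partition function is convex in $x_l'$, and its fluctuations are $O(\sqrt N)$. Its derivative in $x'_l$ is $N^{7/8}2^{-l}$ times the Gibbs mean of the scalar product of $K_l$ and $R_{11}$. The convexity argument of [Pan13, Section 3.2] shows that this scalar product concentrates around its expectation, on average over $x_l'$. By density, each $\mathsf R_{n,-n}$ concentrates.

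Finally, $R_{11}$ is a positive operator of bounded trace. We have $\mathbb E\langle\mathsf R_{n,-n}\rangle=O(n^{-2})$, because $Q_N$ is convex with bounded slope. So high frequencies are uniformly negligible, and (2) follows.

For (3), the same convexity argument makes each $g_p$-term concentrate. Its covariance is $\beta^{-2}\iint R_{ll'}^p$. By (1), this is $r_{ll'}^p+o(1)$ for $l\ne l'$. By (2), it concentrates on a deterministic number for $l=l'$. Gaussian integration by parts gives the identities, as in [Pan13, Section 3.2]. ∎

### 5.2 Proof of Proposition 2.5

We use two results from [Pan13, Chapters 2 and 3]. A limiting overlap array satisfying the Ghirlanda–Guerra identities is nonnegative and is that of a Ruelle cascade, determined by the law $\zeta$ of one overlap. Moreover, the cavity functionals are continuous in the law of the array, and on a cascade they are computed by the Parisi equation.

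For kernels $Q,K$ and a probability measure $\zeta'$ on $[0,2]$, let $u$ solve the equation in (2.1) on $[0,2]$, with $\gamma(t)=\beta\zeta'([0,t])$ and $u(2,\cdot)=f_{Q+K+B-2}$. Define
$$
\mathcal P_Q(K,\zeta')=\beta u(0,0)-\tfrac12(K,Q)-\tfrac14\|Q\|^2+\tfrac{\beta^2}4\int s^2\,\zeta'(ds).
$$
If $\zeta'$ is supported in $[0,q]$, the Cole–Hopf formula gives $u(q,\cdot)=f_{Q+K+B-q}$.

**Lemma 5.2.** *There are a subsequence and deterministic parameters along which Lemma 5.1 holds, $Q_N\to Q\in\mathcal C$, and the law of $r_{12}$ converges to some $\zeta$ on $[0,1]$. For all $K$ and $\zeta'$,*
$$
\mathcal P_Q(0,\zeta)\le\liminf F_N\le\mathcal P_Q(K,\zeta').\tag{5.3}
$$

*Proof.* **Lower bound.** We apply the Aizenman–Sims–Starr scheme [Pan13, Section 3.5]. It bounds $\liminf F_N$ from below by the lower limit of the parameter average of
$$
A_N=\mathbb E\log\Big\langle\int e^{\int z_\sigma(\tau)\varsigma(\tau)d\tau+B[\varsigma]/2}\mu_0(d\varsigma)\Big\rangle-\mathbb E\log\big\langle e^{\mathsf y_\sigma}\big\rangle .
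$$
Here $z$ and $\mathsf y$ are Gaussian fields with covariances $R_{12}(\tau,\tau')$ and $\frac12\|R_{12}\|^2$. The additional $x'$-perturbation contributes only $O(N^{-1/8})$ to each increment of the free energy.

The $A_N$ are uniformly bounded. As in [Pan13, Section 3.5], we can choose parameters for which $A_N$ is at most its average plus $o(1)$, and for which the errors in Lemma 5.1 vanish. Pass to a subsequence that attains the lower limit and along which $Q_N$ and the overlap array converge.

Let $\bar Q=\hat Q/\beta$. Replace $z_\sigma$ by its time average, and add $(Q-\bar Q)[\varsigma]/2$ to the exponent. Replace $\mathsf y$ by a field with covariance $\beta^2r_{12}^2/2$ plus the constant $(\|Q\|^2-\beta^2\bar Q^2)/4$. Gaussian interpolation and Lemma 5.1 show that these replacements cost $o(1)$, since the interpolating cavity densities have bounded moments.

What remains is the usual scalar cavity functional, with self-overlap $\bar Q$. Its two terms converge to $\beta u(0,0)$ and to $\frac14\|Q\|^2-\frac{\beta^2}4\int s^2d\zeta$. This proves the lower bound.

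**Upper bound.** Along the subsequence, the set $\{\|R_{11}-Q\|\le\delta\}$ has Gibbs weight at least $1/2$ with probability tending to one. By Gaussian concentration, restricting to this set changes $F_N$ by $o(1)$. We may then drop the perturbation.

By continuity, assume that $\zeta'$ has finite support. Take its Ruelle cascade, with overlaps $s_{\alpha\alpha'}$ and $s_{\alpha\alpha}=2$. Let $z_{i,\alpha}$ and $\mathsf y_\alpha$ be independent Gaussian fields with covariances $s_{\alpha\alpha'}$ and $N\beta^2s_{\alpha\alpha'}^2/2$. Let $\varphi(t)$ be the restricted free energy of
$$
\sqrt t\Big(\int\sum_{i<j}J_{ij}\sigma_i\sigma_j+\mathsf y_\alpha\Big)+\sqrt{1-t}\sum_iz_{i,\alpha}\int\sigma_i+\frac12\sum_i\big((1-t)(Q-2)+B\big)[\sigma_i].
$$
Gaussian integration by parts gives
$$
\varphi'(t)=\mathbb E\Big\langle\tfrac14\|R_{11}-2\|^2-\tfrac12(Q-2,R_{11})-\tfrac14\|R_{12}-s_{\alpha^1\alpha^2}\|^2\Big\rangle_t+o(1).
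$$
Hence $\varphi'(t)\le\beta^2-\frac14\|Q\|^2+O(\delta)+o(1)$.

At $t=1$, we have $\varphi(1)=F_N+\beta^2-\frac{\beta^2}4\int s^2d\zeta'+o(1)$. At $t=0$, insert $\frac12\sum_iK[\sigma_i]$, which equals $\frac N2(K,Q)+O(N\delta)$ on the restricted set, and then remove the restriction. This gives $\varphi(0)\le\beta u(0,0)-\frac12(K,Q)+O(\delta)$. Let $\delta\to0$. ∎

Put $q=\max\operatorname{supp}\zeta$ and $\Lambda=Q-q$.

**Lemma 5.3.** *We have $\Lambda\in\mathcal C$.*

*Proof.* Take $n+1$ replicas, and let $a=n^{-1}\sum_{l=2}^{n+1}\sigma^l(0)$. Let $\mathcal A$ be the event that $R_{1l}(0,0)>q-\delta$ for all $2\le l\le n+1$. By Jensen's inequality, its probability is asymptotically at least $\zeta((q-\delta,1])^n>0$.

Let $c$ be a continuous function on $[0,\beta/2]$, with integral $\bar c$. The event $\mathcal A$ depends on $\sigma^1$ only through $\sigma^1(0)$. So reflection positivity in the first replica gives
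$$
\mathbb E\Big\langle\mathbf 1_{\mathcal A}\,\frac1N\sum_i\prod_\pm\Big(\int_0^{\beta/2}c(\tau)\sigma_i^1(\pm\tau)\,d\tau-\bar c\,a_i\Big)\Big\rangle\ge0 .
$$
Now use Lemma 5.1. On $\mathcal A$, the overlap of $a$ with $\sigma^1(\tau)$ is asymptotically constant in $\tau$ and at least $q-\delta$. Also $|a|^2/N\le q+1/n+o(1)$. Therefore
$$
\int_0^{\beta/2}\!\!\int_0^{\beta/2}c(\tau)c(\tau')\big(Q(\tau+\tau')-q\big)\,d\tau\,d\tau'\ge-\bar c^{\,2}(2\delta+1/n).
$$

Let $n\to\infty$ and $\delta\to0$. The function $(\tau,\tau')\mapsto\Lambda(\tau+\tau')$ is then positive semidefinite. By Widder's theorem [Wid34], a continuous function with this property is the two-sided Laplace transform of a positive measure. By uniqueness, that measure is $\nu_Q-q\delta_0$. ∎

**The equations.** By (5.3), the pair $(0,\zeta)$ minimizes $\mathcal P_Q$. The derivative of $\beta u(0,0)$ in the direction $K$ is $\frac12\mathbb E\langle K[\sigma]\rangle_{\Lambda+B,h_q}$. It must equal $\frac12(K,Q)$ for every $K$, which is (S1).

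By the first variation formula [EMS21, Proposition 6.8], the derivative of $\mathcal P_Q$ in the direction $\zeta'-\zeta$ is
$$
\frac{\beta^2}2\int\mathcal G\,d(\zeta'-\zeta),\qquad \mathcal G(r)=\int_r^2(\Gamma(t)-t)\,dt .
$$
Thus every $r\in\operatorname{supp}\zeta$ minimizes $\mathcal G$ on $[0,2]$. This gives $\mathcal G(r)=\mathcal G(q)$, $\Gamma(r)=r$ and $\Gamma'(r)\le1$. The last two also hold at $r=0$, because $\Gamma(0)=0$ by symmetry. So (S2) holds. Furthermore $\mathsf P=\mathcal P_Q(0,\zeta)=\liminf F_N$, and (5.1) gives the bound on $\mathsf P$.

**The energy.** In the perturbed model, multiply both $J$ and $b$ by a parameter $t$. The free energy is convex in $t$, since it is the logarithm of the trace of the exponential of an affine function of $t$. At $t=0$ it is at most $\log2+\beta^2\varepsilon/2+o(1)$. At $t=1$ it is at least $\beta e_*-o(1)$.

By Gaussian integration by parts, its derivative at $t=1$ is
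$$
\beta\kappa(Q_N)+\tfrac12\mathbb E\big\langle\|R_{11}\|^2-\|R_{12}\|^2\big\rangle+o(1).
$$
By Lemmas 5.1 and 2.2, this converges to $\beta\mathsf E$. Convexity gives $\beta\mathsf E\ge\beta e_*-\log2-\beta^2\varepsilon/2$. ∎

### 5.3 Proof of Theorem 1

Let $(q_\varepsilon,\Lambda_\varepsilon,\zeta_\varepsilon)$ be the solutions given by Proposition 2.5. The kernels $\Lambda_\varepsilon$ have mass at most $1$ and second spectral moment $4b^2$. So the solutions converge along some sequence $\varepsilon\to0$, to a triple $(q,\Lambda,\zeta)$ with $\Lambda\in\mathcal C$.

Extend the Parisi equations to $[0,2]$ as above. The $x$-derivatives of their solutions converge uniformly, and hence so do $\Gamma$, $\Gamma'$ and $L$. Every point of $\operatorname{supp}\zeta$ is a limit of points of $\operatorname{supp}\zeta_\varepsilon$. Therefore (S1) and (S2) pass to the limit, and $\mathsf P=F(\beta)$. The limit is an equilibrium solution, and $\mathsf D_\varepsilon\to\mathsf D$.

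By Propositions 2.4 and 2.5, some algorithm has asymptotic expected value at least
$$
e_*-\mathsf D_\varepsilon-\frac{2+\log2}\beta-\frac{\beta\varepsilon}2 .
$$
For small $\varepsilon$ in the sequence, this exceeds $e_*-\mathsf D-3/\beta$. The second inequality of the theorem is Lemma 2.2. ∎

## Appendix A. State evolution: proof of Proposition 3.1 and Lemma 3.2

Run the circuit up to and including the site unitaries of round $r$. Insert finitely many operators $Y_i$ next to the gates $W_1,\dots,W_{r-1}$, and apply finitely many $X_i$ or $Y_i$ at the end. A *correlator of depth $r$* is the scalar product of two vectors obtained in this way. With $n$ insertions in total, its absolute value is at most $2^n$. If all insertions occur by round $r'$, the later gates cancel and the correlator has depth $r'$.

**Claim.** Consider a correlator whose insertions lie on a fixed set $S$ of sites. Its expectation converges to the product, over $S$, of the corresponding single-site correlators with kernel $K_*$. The same holds after deleting a bounded number of other sites. By permutation symmetry, the convergence is uniform in the choice of sites.

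We use induction on $r$. For $r=1$ there are no interactions.

For the inductive step, label the gates in the two vectors by $c=(n,\pm)$ with $n<r$. Put $\tilde\theta_c=\pm\theta_n$. Insert the spectral projections of every $Y_i$ at every gate, and call the eigenvalues $y_i^c$. The gates then contribute the phase
$$\exp\Big(i\sum_{j<k}J_{jk}\sum_c\tilde\theta_cy_j^cy_k^c\Big).$$

Average over the couplings that touch $S$. Those inside $S$ give a factor $1+O(1/N)$, which depends only on $(y_j)_{j\in S}$. The others give
$$
\prod_{j\in S}\exp\Big(-\frac12\sum_{c,c'}\tilde\theta_c\tilde\theta_{c'}y_j^cy_j^{c'}\mathsf R_{cc'}\Big),\qquad \mathsf R_{cc'}=\frac1N\sum_{k\notin S}y_k^cy_k^{c'}.\tag{A.1}
$$

There are boundedly many choices of $(y_j)_{j\in S}$. Fix one, and expand (A.1) in powers of $\mathsf R$. Sum a monomial of degree $n$ over the remaining eigenvalues. The result is, up to a factor $(1-|S|/N)^n$, an average of correlators of the system with $S$ deleted. These have depth at most $r-1$ and $2n$ insertions.

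The bound $4^n$ lets us take the limit term by term. By induction, each $\mathsf R_{cc'}$ may be replaced by the entry of $K_*$ in which the two insertions stand in the order they have in the scalar product.

By the Weyl relations, the resulting factor in (A.1) is exactly the vacuum expectation of the ordered product of the operators $\exp(i\tilde\theta_cy_j^c\phi(v_n))$. Summing over $(y_j)_{j\in S}$ proves the claim, and with it the first part of Proposition 3.1.

For (3.2), Gaussian integration by parts gives
$$
\mathbb E\,J_{jk}\langle Y_j(p)Y_k(p)\rangle=\frac iN\sum_{r<p}\theta_r\,\mathbb E\big\langle[Y_j(p)Y_k(p),\,Y_j(r)Y_k(r)]\big\rangle .
$$
Both terms of each commutator are correlators. By the claim and (3.1), the average of the commutator over $j<k$ tends to $2i\operatorname{Im}[K_*(p,r)^2]$. This proves (3.2).

For Lemma 3.2, the single-site process with kernel $K$ is given by (A.1) with $\mathsf R$ replaced by $K$. Differentiate along the segment from $K$ to $K'$, which consists of positive semidefinite matrices. Each pair $(n,n')$ produces four terms, one for each choice of signs. Each term has a coefficient of size $\frac12\theta_n\theta_{n'}|K-K'|(n,n')$. It multiplies a scalar product with four insertions of norm at most $2$, which is at most $16$. This gives the constant $32$. ∎
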